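\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\title[Short closed geodesics]{Short closed geodesics, positive scalar curvature and small volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a closed Riemannian $3$-manifold with scalar curvature at least $6$ contains a non-trivial closed geodesic of length at most $70$. The previous bound, due to Liokumovich, Maximo and Rotman, was $22500$, and no bound below $2\pi$ is possible. We also construct, in every dimension $n\ge4$, closed manifolds of arbitrarily small volume with no closed geodesic of length at most $1$. This answers a question of Gromov in the negative.
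\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Fet and Lusternik \cite{LF}, every closed Riemannian manifold $M^n$ carries a non-trivial closed geodesic. We write $l(M)$ for the length of a shortest one. Gromov's systolic inequality \cite{Gr83} gives $l(M)\le c(n)\vol(M)^{1/n}$ when $M$ is essential, and Gromov asked whether such a bound holds for all closed manifolds. It does for surfaces, the case of the sphere being due to Croke \cite{Cr}. In higher dimensions the volume is known to bound the length of a geodesic loop (Sabourau \cite{Sab}) and of a stationary geodesic net (Nabutovsky and Rotman \cite{NR}), but these objects need not be closed geodesics.

More is known under curvature assumptions. If $\mathrm{Ric}\ge n-1$, then $l(M)\le 8\pi n$ by Rotman \cite{Rot}, and Rademacher \cite{Rad} improved this to $\pi n$. Gromov \cite{Gr18} conjectured that a positive lower bound on the scalar curvature $R_g$ is already enough. Liokumovich, Maximo and Rotman \cite{LMR} proved this in dimension $3$, with $l(M)\le 22500$ when $R_g\ge6$. As far as we know, their bound has not been improved since. Our main result is the following.

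\begin{mainthm}\label{thm:A}
Every closed Riemannian $3$-manifold with $R_g\ge 6$ contains a non-trivial closed geodesic of length at most $70$ and Morse index at most $2$.
\end{mainthm}

The unit sphere has $l=2\pi$, so Theorem \ref{thm:A} is within a factor of $12$ of the best possible bound. We expect that $2\pi$ is the optimal constant, but we do not prove this.

As in \cite{LMR}, the essential case is the $3$-sphere, where the geodesic comes from a two-parameter family of short curves. Let $\Lambda M$ be the space of closed curves in $M$ and $\Lambda_0M$ the subspace of constant curves.

\begin{mainthm}\label{thm:B}
Let $M$ be a Riemannian $3$-sphere with $R_g\ge6$. There are a compact $2$-dimensional polyhedron $Y$ and a family $Y\to\Lambda M$ of curves of length less than $70$ that cannot be homotoped into $\Lambda_0M$.
\end{mainthm}

We do not settle Gromov's scalar curvature conjecture for $n\ge4$. According to the recent preprint \cite{OAI}, a bound $R_g\ge1$ implies a bound on the codimension-two Urysohn width in all these dimensions, and one might hope to deduce the conjecture from this. Our last result shows that a width bound alone is not enough. It also answers Gromov's question about the volume.

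\begin{mainthm}\label{thm:C}
For every $n\ge4$ there is a closed $n$-manifold carrying Riemannian metrics with $l>1$ and arbitrarily small volume. For $n\ge8$ the manifold and the metrics can be chosen so that, in addition, there are maps to $(n-2)$-dimensional polyhedra whose fibers have arbitrarily small diameter.
\end{mainthm}

These metrics are not claimed to have positive scalar curvature. The manifolds are not simply connected, and the volume question remains open for $n=3$ and for spheres of dimension at least $3$.

\subsection{Proof overview}
We write $|\alpha|$ for the length of a path. We write $\alpha\sim_r\beta$ if $\alpha$ and $\beta$ are homotopic with fixed endpoints through paths of length at most $r$.

Let $D$ be a disc, always closed and with piecewise smooth boundary, in a Riemannian surface $S$. Its \emph{inradius} $\rho(D)$ is the largest distance from a point of $D$ to $\partial D$. Its \emph{excess} $\exc(D)$ is the infimum of the numbers $e\ge0$ such that
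\[
\alpha\sim_{\max\{|\alpha|,|\beta|\}+e}\beta\quad\text{in }S
\]
whenever $\alpha,\beta$ are the two arcs of $\partial D$ from a point $p$ to a point $q$. We allow $p=q$, in which case one arc is constant. Our first ingredient is the following estimate.

\begin{mainthm}\label{thm:D}
If $\Area(D)\le a$, then for every integer $j\ge0$,
\[
\exc(D)\le 2(j+1)\rho(D)+(4+4\sqrt2)\sqrt{2^{-j}a}.
\]
\end{mainthm}

Estimates of this kind, with the diameter in place of the inradius, were proved by Liokumovich, Nabutovsky and Rotman \cite{LNR} and by Papasoglu \cite{Pap}, with coefficients $686$ and $1000$ in front of $\sqrt a$. We use induction on the area, as in \cite{LNR}. The cuts are adapted from the planar separator theorem of Lipton and Tarjan \cite{LT} and from Baker's shifting argument \cite{Ba}.

In Section \ref{sec:reduction} we reduce Theorem \ref{thm:A} to Theorems \ref{thm:B} and \ref{thm:D}. In Section \ref{sec:homotopies} we prove Theorem \ref{thm:D} and apply it to a singular foliation of $S^3$ by spheres of area at most about $4\pi$, constructed by Liokumovich and Maximo \cite{LM}. The idea of combining such a foliation with stable minimal discs comes from \cite{LM,LMR}. The authors of \cite{LMR} build a special foliation by a discrete flow. We show instead that in \emph{any} foliation by spheres of bounded area, two paths near a leaf are joined by a short homotopy in $M$.

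In Section \ref{sec:family} we construct a map $\varphi:M\to M$ of degree zero and cover $M$ by two sets, on each of which $x$ is joined to $\varphi(x)$ by a continuous family of short paths. Where the sets meet, the two families form closed curves. If these curves could be contracted, $\varphi$ would be homotopic to the identity. This is a quantitative use of Schwarz's covers by sets carrying local sections \cite{Sch}. Section \ref{sec:examples} is independent of the others and proves Theorem \ref{thm:C}.

\subsection{Conventions}
Paths are Lipschitz, and families of paths are continuous in the uniform topology. We use three standard facts.
\begin{enumerate}
\item[(H1)] A backtrack can be removed, and an arc in a small convex ball can be straightened, by a homotopy that does not increase length.
\item[(H2)] Given $\ell,\eps>0$, two paths of length at most $\ell$ with the same endpoints satisfy $\alpha\sim_{\max\{|\alpha|,|\beta|\}+\eps}\beta$ once they are uniformly close enough. (Pass to inscribed geodesic polygons with a bounded number of vertices.)
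\item[(H3)] Suppose a family of closed curves of length at most $L$, parametrized by a compact $k$-dimensional polyhedron, cannot be homotoped into $\Lambda_0M$. Then $M$ has a non-trivial closed geodesic of length at most $L$ and index at most $k$. For bumpy metrics this is Morse theory \cite{Bott}, and the general case follows by approximation.
\end{enumerate}

\section{Reduction to the $3$-sphere}\label{sec:reduction}

We need the following estimates for stable surfaces; see \cite{SY}, \cite[Proposition A.1]{MN} and \cite[Theorems 2.1 and 2.3]{LM}. Their proofs use only the stability inequality, so they apply to immersions.

\begin{theorem}\label{thm:stable}
Let $\Sigma$ be a compact, connected, two-sided stable minimal surface immersed in a $3$-manifold with $R_g\ge6$. If $\Sigma$ is a sphere, then $\Area(\Sigma)\le4\pi/3$. If $\partial\Sigma\ne\emptyset$, then every point of $\Sigma$ is within intrinsic distance $2\pi/3$ of $\partial\Sigma$.
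\end{theorem}

A closed geodesic in a finite cover projects to a closed geodesic, possibly iterated, with the same length and index. We may therefore assume that $M$ is orientable. If $\pi_2(M)=0$, the classification of $3$-manifolds of positive scalar curvature \cite{GL,Per} shows that $M$ is covered by $S^3$. In this case Theorem \ref{thm:A} follows from Theorem \ref{thm:B} and (H3). The remaining case is covered by the next result; the corresponding bound in \cite{LMR} is $400\pi/3$.

\begin{theorem}
Let $M$ be a closed orientable $3$-manifold with $R_g\ge6$ and $\pi_2(M)\neq0$. Then $M$ contains a non-trivial closed geodesic of length at most $23$ and index at most $1$.
\end{theorem}

\begin{proof}
By Meeks and Yau \cite{MY}, the area is minimized among non-contractible maps $S^2\to M$ by an immersed sphere $\Sigma$, which is stable. Let $S$ be $\Sigma$ with one point removed, and let $D$ be $\Sigma$ with a tiny disc around that point removed. Theorem \ref{thm:stable} and Theorem \ref{thm:D} with $j=1$ give
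\[
\exc(D)\le \frac{8\pi}{3}+(4+4\sqrt2)\sqrt{\frac{2\pi}{3}}<22.4.
\]
So $\partial D$ contracts in $S$ through based loops of length less than $23$. It also contracts across the tiny disc. The two contractions form a circle of based loops that sweeps out $\Sigma$ with degree $\pm1$.

This circle cannot be homotoped into $\Lambda_0M$, since otherwise a lift of $\Sigma$ would be null-homologous in the universal cover of $M$. Now apply (H3).
\end{proof}

\section{Short homotopies in discs and near leaves}\label{sec:homotopies}

\subsection{Area and inradius control the excess}
Suppose a path $P$ contains an arc of $\partial D$, and $P'$ is obtained by replacing this arc with the complementary one. We say that $P'$ is obtained by \emph{crossing} $D$. By definition,
\begin{equation}\label{eq:cross}
P\sim_rP'\quad\text{for every }r>\max\{|P|,|P'|\}+\exc(D).
\end{equation}

\begin{lemma}\label{lem:wheel}
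Let $U$ be a disc, and let $H_1,H_2,\dots$ be finitely many disjoint discs in its interior (possibly none), each of perimeter at most $b$. Let $W$ be the complement in $U$ of their interiors. Suppose that every point of $W$ is joined to $\partial U$ by a path in $W$ of length at most $s$. Let $\mu$ be either the area or the length measure of $\partial U$, and suppose that $\mu(U)\le2m$ and $\mu(H_i)\le m$ for all $i$.

Then for every $\eps>0$ there are finitely many discs $U'\subset U$ with $\mu(U')\le m+\eps$ and $|\partial U'|\le|\partial U'\cap\partial U|+2s+b+\eps$, such that
\[
\exc(U)\le 2s+b+\eps+\max_{U'}\exc(U').
\]
\end{lemma}

\begin{proof}
Let $\eps'\ll\eps$. Triangulate $W$ so that the triangles have perimeter and measure less than $\eps'$, and every vertex is joined to $\partial U$ by an edge path of length less than $s+\eps'$. (Start with a fine triangulation, add nearly shortest paths from its vertices to $\partial U$, and subdivide.) Choose a forest of shortest edge paths to $\partial U$.

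Call the triangles and the discs $H_i$ \emph{faces}. The edges lying neither in the forest nor in $\partial U$ are dual to the edges of a tree whose vertices are the faces. This tree has a centroid, that is, a face $F$ whose removal leaves components of measure at most $m$.

Let $v_1,\dots,v_k$ be the vertices of $F$ in cyclic order, and let $\tau_i$ be the forest path from $\partial U$ to $v_i$. Together with the edge $v_iv_{i+1}$, the paths $\tau_i$ and $\tau_{i+1}$ cut off either one of these components or nothing. The $\tau_i$ do not cross each other. After shrinking $F$ slightly and pulling them apart, they become disjoint arcs from points $z_i\in\partial U$ to $\partial F$. They divide $U$ into $F$ and sectors $S_1,\dots,S_k$, with $S_i$ between $\tau_i$ and $\tau_{i+1}$. These discs are the $U'$, and they satisfy the stated bounds on measure and perimeter.

Let $\alpha,\beta$ be the two arcs of $\partial U$ from $p$ to $q$. We may assume that $p,q$ differ from the $z_i$, that $\alpha$ passes through $z_1,\dots,z_j$ with $j\ge1$, and that $\beta$ passes through $z_k,\dots,z_{j+1}$. Write $P(i,i')$ for a path that follows $\alpha$ or $\beta$ from $p$ to $z_i$, runs along $\tau_i$, along an arc of $\partial F$ and back along $\tau_{i'}$, and then follows $\alpha$ or $\beta$ from $z_{i'}$ to $q$.

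Inserting a backtrack turns $\alpha$ into $P(1,1)$. Crossing $S_1,\dots,S_{j-1}$ in turn leads to $P(1,j)$. If $j=k$, we then cross $F$ and $S_k$ and arrive at $\beta$.

If $j<k$, we pass in the same way from $\beta$ through $P(k,k),P(k,k-1),\dots$ to $P(k,j+1)$. The parts of $P(1,j+1)$ and $P(k,j)$ that lie on $\partial U$ have total length at most $|\alpha|+|\beta|$. By symmetry we may assume that the part belonging to $P(1,j+1)$ has length at most $\max\{|\alpha|,|\beta|\}$. We cross $S_j$ to go from $P(1,j)$ to $P(1,j+1)$, then cross $F$, and then cross $S_k$ to reach $P(k,j+1)$.

Every path in these chains has length at most $\max\{|\alpha|,|\beta|\}+2(s+\eps')+|\partial F|$, up to the small perturbation. The lemma follows from \eqref{eq:cross}.
\end{proof}

The next lemma halves the area at a cost that does not involve the inradius.

\begin{lemma}\label{lem:halving}
Let $\Area(D)\le a$ and $\eps>0$. There are finitely many discs $D'\subset D$ with $\Area(D')\le a/2+\eps$ and $|\partial D'|\le|\partial D|+2\sqrt{2a}+\eps$, such that
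\[
\exc(D)-2\rho(D)\le 2\sqrt{2a}+\eps+\max_{D'}\big(\exc(D')-2\rho(D')\big).
\]
\end{lemma}

\begin{proof}
By (H2) we may round the corners of $D$ from the inside and assume that $\partial D$ is smooth. Let $f$ be the distance to $\partial D$. For almost every $t$, the set $\{f=t\}$ is a finite union of disjoint piecewise smooth Jordan curves \cite{Har}. The components of $\{f>t\}$ are then the insides of these curves, because $\{f\le t\}$ is connected. Note also that
\begin{equation}\label{eq:inradius}
\rho(D')\le\rho(D)-t\quad\text{for every disc }D'\subset\{f\ge t\}.
\end{equation}

Put $s=\sqrt{a/2}$, so that $2s+a/s=2\sqrt{2a}$. By the coarea formula we can choose $t_1\in(0,s)$ so that the levels $t_i=t_1+(i-1)s$, $i\ge1$, are as above and have total length at most $a/s$. Set $t_0=0$ and $U_0=D$.

For each $i\ge1$, at most one component of $\{f>t_i\}$ has area greater than $a/2$. Let $U_1\supset\dots\supset U_N$, with $N\ge0$, be the closures of these components, and let $\gamma_i=\partial U_i$. A shortest path $\tau$ from $\partial D$ to $U_N$ meets each $\gamma_i$ once, at distance $t_i$ from $\partial D$.

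For $0\le i<N$, let $D_i$ be the annulus between $\gamma_i$ and $\gamma_{i+1}$, slit along $\tau$. We open the slit slightly to make $D_i$ an embedded disc, which changes all estimates by arbitrarily little. Each $D_i$ has area less than $a/2$.

Apply Lemma \ref{lem:wheel} to $U_N$, with $\mu$ the area and $m=a/2$. The $H_i$ are the closures of the components of $\{f>t_{N+1}\}$ in $U_N$, and $b$ is the length of $\{f=t_{N+1}\}$. This produces discs $U'$. We take the $D_i$ and the $U'$ as the discs $D'$; they satisfy the bounds on area and perimeter. If $N=0$, the required inequality follows from Lemma \ref{lem:wheel} and \eqref{eq:inradius}.

Suppose $N\ge1$. Let $\alpha,\beta$ be complementary arcs of $\partial D$, with $\tau$ starting on $\alpha$. Let $P_i$ be $\alpha$ with the following loop inserted: go along $\tau$ to $\gamma_i$, once around $\gamma_i$, and back. Then $|P_i|\le|\alpha|+2t_i+|\gamma_i|$.

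Orient the $\gamma_i$ suitably. Crossing $D_0$ takes $\beta$ to $P_1$, and crossing $D_i$ takes $P_i$ to $P_{i+1}$. Crossing $U_N$ takes $P_N$ to $\alpha$ with a backtrack. By \eqref{eq:cross}, $\exc(D)$ is at most the largest of the numbers
\[
2t_i+2s+\frac as+\exc(D_i),\qquad 2t_N+|\gamma_N|+2s+b+\eps+\exc(U').
\]
We have $|\gamma_N|+b\le a/s$. By \eqref{eq:inradius}, $t_i\le\rho(D)-\rho(D_i)$ and $t_N\le\rho(D)-\rho(U')$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Put $\ell=|\partial D|+10\sqrt a+1$. We first claim that for discs $D'\subset D$ of perimeter at most $\ell$, the excess tends to $0$ uniformly as the area tends to $0$.

By (H1) there is $r_0>0$ such that discs in $D$ of perimeter less than $r_0$ have excess $0$. Choose $k$ with $2^{-k}\ell<r_0/2$. If $\Area(D')$ is small, then $\rho'=\rho(D')$ is small, because $D'$ contains a ball of $S$ of radius $\rho'$. Apply Lemma \ref{lem:wheel} $k$ times, with no discs $H_i$, with $s=\rho'$, and with $\mu$ the length measure of the current boundary. The resulting discs have perimeter at most $2^{-k}\ell+4\rho'+4\eps<r_0$. Hence $\exc(D')\le k(2\rho'+\eps)$, which proves the claim.

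Now apply Lemma \ref{lem:halving} repeatedly, with rapidly decreasing errors, until the areas are as small as we wish. Since
\[
\sum_{i\ge0}2\sqrt{2\cdot2^{-i}a}=(4+4\sqrt2)\sqrt a<10\sqrt a,
\]
all perimeters stay below $\ell$, and the claim gives the case $j=0$.

For $j>0$, first apply Lemma \ref{lem:wheel} $j$ times, with no discs $H_i$, with $s=\rho(D)$, and with $\mu$ the area. Then apply the case $j=0$ to the resulting discs.
\end{proof}

\subsection{Paths near a leaf}
Until the end of Section \ref{sec:family}, $M$ is a $3$-sphere with $R_g\ge6$. We use the following result of Liokumovich and Maximo, which rests on the area estimates of Marques and Neves \cite{MN}.

\begin{theorem}[{\cite[Theorem 1.3(a)]{LM}}]
For every $A>4\pi$ there is a Morse function on $M$ such that every component of every regular level set is a $2$-sphere of area at most $A$.
\end{theorem}

Set $w=5.02$ and $E=24.7$. Since $\sqrt{8\pi}<5.014$ and $4\pi+(4+4\sqrt2)\sqrt{\pi/2}<24.67$, we can fix $A>4\pi$ so that
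\begin{equation}\label{eq:constants}
\sqrt{2A}<w,\qquad E_0:=4\pi+(4+4\sqrt2)\sqrt{A/8}<E.
\end{equation}

We may assume that the critical values are distinct. Indeed, start with a slightly smaller $A$, lower the critical points of index $2$ slightly, and raise those of index $1$. The new level components are then close to compressions of old ones.

We call the components of level sets \emph{leaves}. Let $T$ be the graph of leaves (the Reeb graph), with any path metric, and let $\Pi:M\to T$ be the projection. A singular leaf is either a point, or a union of two spheres meeting at a conical point. In the second case it is a limit of regular leaves that are connected sums of the two spheres. In particular, its area is at most $A$.

\begin{proposition}\label{prop:leaf}
There is $\delta>0$ with the following property. If $\alpha,\beta$ are paths in $M$ with the same endpoints, of length at most $3w$, and $\diam\Pi(\alpha\cup\beta)<10\delta$, then $\alpha\sim_{\max\{|\alpha|,|\beta|\}+E}\beta$.
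\end{proposition}

\begin{proof}
We first show that if $\alpha,\beta$ lie in one leaf $\Sigma$, then
\begin{equation}\label{eq:leaf}
\alpha\sim_r\beta\quad\text{in $M$, for every }r>\max\{|\alpha|,|\beta|\}+E_0.
\end{equation}

Suppose that $\Sigma$ is regular and that $\alpha\cup\beta$ is a Jordan curve. By (H2) we may assume that this curve is smooth. It bounds a disc in $\Sigma$ of area at most $A/2$. Hence it bounds a least area disc in $M$ of area at most $A/2$ \cite{Mor}. This disc is smooth up to the boundary \cite{HH}, immersed in its interior \cite{Gul}, and stable. Its compact subdiscs have inradius at most $2\pi/3$ by Theorem \ref{thm:stable}. They therefore have excess at most $E_0$, by Theorem \ref{thm:D} with $j=2$. Letting them exhaust the disc and using (H2), we obtain \eqref{eq:leaf}.

Next let $\alpha$ be any path in a regular leaf, and let $\gamma$ be a shortest path in $\Sigma$ with the same endpoints. By (H2) we may put $\alpha$ in general position. Remove simple loops from $\alpha$, one at a time, until it is simple. Then take the arcs of $\alpha$ between consecutive intersections with $\gamma$, and replace them one at a time by the corresponding arcs of $\gamma$. Finally, remove backtracks.

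None of these steps increases the length. Apart from the removal of backtracks, each replaces an arc of a Jordan curve by the complementary arc. Thus $\alpha\sim_r\gamma$ for every $r>|\alpha|+E_0$. The same holds for $\beta$, and \eqref{eq:leaf} follows.

Paths in a singular leaf with a conical point can be approximated, uniformly and with arbitrarily small increase of length, by paths in a nearby connected sum. So \eqref{eq:leaf} holds in every leaf by (H2).

If the proposition failed for a sequence $\delta\to0$, a subsequence of the offending pairs would converge uniformly to a pair of paths in one leaf. Length is lower semicontinuous and $E_0<E$, so this contradicts \eqref{eq:leaf} and (H2).
\end{proof}

\subsection{A cover of multiplicity three}

\begin{definition}
A path $\alpha$ is \emph{short} if $|\alpha|<w$ and $\diam\Pi(\alpha)<\delta$.
\end{definition}

\begin{proposition}\label{prop:cover}
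There is a finite cover of $M$ by connected open sets $V_i$, with no point in more than three of them, that has the following property. Whenever $V_i\cap V_j\cap V_k\neq\emptyset$, where the indices need not be distinct, any two points of $V_i\cup V_j\cup V_k$ are joined by a short path.
\end{proposition}

\begin{proof}
Choose a continuous section $o:T\to M$ of $\Pi$ that passes through all critical points. Let $h(x)$ be the distance from $o(\Pi(x))$ to $x$ within the leaf of $x$. The function $h$ is continuous. Indeed, leaves converge smoothly away from the critical points, and in a small Morse chart each local sheet has small intrinsic diameter.

Let $C$ be a connected component of a fiber of $(\Pi,h):M\to T\times\R$. We claim that any $x,y\in C$ are at distance $d\le\sqrt{2A}$ in their leaf. The proof is a variant of Besicovitch's length--area argument.

We may assume that $h=R>0$ on $C$. Then $C$ lies in a sphere $\Sigma$, which is a leaf or one half of a singular leaf, and $R\ge d/2$. The map $\Phi=(h,\operatorname{dist}_\Sigma(x,\cdot)):\Sigma\to\R^2$ is Lipschitz, with Jacobian at most $1$. Consider a point $z=(R-u,v)$ with $0<u<d/2$ and $u<v<d-u$. Form a loop from shortest paths joining the base point to $x$ and to $y$, and a path from $x$ to $y$ in the open set $\{h>R-u\}$.

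The image of this loop under $\Phi$ crosses the line $\{R-u\}\times\R$ exactly twice, once at height $u$ and once at height at least $d-u$. It therefore winds around $z$. Thus $\Sigma\setminus\Phi^{-1}(z)$ is not simply connected, and $\Phi^{-1}(z)$ has at least two points. The points $z$ fill a triangle of area $d^2/4$, so the area formula gives $A\ge d^2/2$. This proves the claim.

The $2$-dimensional polyhedron $T\times[0,\max h]$ has arbitrarily fine open covers of multiplicity three. Take the components of the preimages of the sets in such a cover, and pass to a finite subcover of $M$. Suppose that the required property fails for arbitrarily fine covers. The offending unions $V_i\cup V_j\cup V_k$ are connected, so a subsequence of their closures converges to a connected subset of a fiber of $(\Pi,h)$. By the claim and \eqref{eq:constants}, any two points sufficiently close to this subset are joined by a short path. This is a contradiction.
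\end{proof}

\section{A two-parameter family of short closed curves}\label{sec:family}

In this section we prove Theorem \ref{thm:B}. Fix $\eps>0$, very small in terms of $\delta$, $\Pi$ and the convexity radius of $M$. The implied constants in $O(\eps)$ are universal.

Let $x',y'$ be within $O(\eps)$ of the endpoints of a path. The \emph{correction} of the path to $x',y'$ is obtained by adding minimizing geodesics at its ends. It depends continuously on the path and on $x',y'$. We call a path \emph{$r$-good} if it is $\sim_{r+O(\eps)}$ to a correction of a short path. In particular, such a path has length at most $r+O(\eps)$.

\begin{lemma}\label{lem:interpolate}
Let $r\ge w+E$, and let $x(t),y(t)$, $t\in[0,1]$, be paths whose images have diameter at most $\eps$. Suppose $r$-good paths from $x(t)$ to $y(t)$ are given for $t=0$ and $t=1$. Then they extend to a continuous family of $r$-good paths from $x(t)$ to $y(t)$, $t\in[0,1]$.
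\end{lemma}

\begin{proof}
Correct the second path to $x(0),y(0)$. Proposition \ref{prop:leaf}, applied to the two corrected short paths, shows that the result is $\sim_{r+O(\eps)}$ to the first path. Correct the $t$-th path of this homotopy to $x(t),y(t)$. Near $t=1$, remove the two resulting backtracks.
\end{proof}

\subsection{A map of degree zero}
Let $Q$ be the nerve of the cover from Proposition \ref{prop:cover}, so that $\dim Q\le2$. For a simplex $\sigma$ of $Q$, let $V_\sigma$ be the union of the sets corresponding to its vertices.

Triangulate $M$ by simplices of diameter less than $\eps$, so finely that the closed star of each vertex $v$ lies in some $V_{i(v)}$. The assignment $v\mapsto i(v)$ defines a simplicial map $\nu:M\to Q$. If $\nu(x)$ is in the interior of $\sigma$, then $x\in V_\sigma$.

We define a map $\psi:Q\to M$. Send each vertex $i$ to a point of $V_i$, and each edge $ij$ to a path in $V_i\cup V_j$. For a triangle $\sigma$, this gives a loop $\lambda(\theta)$, $\theta\in\partial\sigma$, in $V_\sigma$. Choose a point $o_\sigma\in V_\sigma$. Subdivide $\lambda$ finely, join $o_\sigma$ to the subdivision points by short paths, and apply Lemma \ref{lem:interpolate}. We obtain a continuous family of $(w+E)$-good paths $\kappa_\theta:[0,1]\to M$ from $o_\sigma$ to $\lambda(\theta)$.

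Let $\sigma'$ be a smaller concentric triangle in $\sigma$, with polar coordinates $(\theta,t)$, $t\in[0,1]$. On $\sigma'$ put $\psi(\theta,t)=\kappa_\theta(t)$. On $\sigma\setminus\sigma'$ let $\psi$ be the radial projection to $\partial\sigma$ followed by $\lambda$.

The map $\varphi=\psi\circ\nu:M\to M$ factors through $Q$, so it has degree zero.

\subsection{Two families of paths}

\begin{proposition}\label{prop:two}
There are subpolyhedra $M_0,M_1$ with disjoint interiors and $M_0\cup M_1=M$, and continuous families $\{\alpha^i_x\}_{x\in M_i}$, $i=0,1$, of paths from $x$ to $\varphi(x)$ of length at most $2w+E+O(\eps)$.
\end{proposition}

\begin{proof}
Let $K=\bigcup_\sigma\nu^{-1}(\sigma')$, and let $B$ be the closure of $M\setminus K$. For $x\in B$, the points $x$ and $\varphi(x)$ lie in a common $V_\sigma$, so they are joined by a short path.

\emph{Step 1: the paths on $K$.} The set $K$ misses the $1$-skeleton of $M$. It therefore meets the $2$-skeleton in disjoint compact pieces, each inside one triangle. Let $K_0$ be the union of small disjoint regular neighbourhoods of these pieces in $K$, and let $K_1$ be the closure of $K\setminus K_0$. Every component of $K_0$ or $K_1$ has diameter $O(\eps)$ and is mapped by $\nu$ into a single $\sigma'$.

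For each such component, choose a short path from one of its points to $o_\sigma$. For $x$ in the component, with $\nu(x)=(\theta,t)$, correct this path to start at $x$ and then follow $\kappa_\theta|_{[0,t]}$. This defines $\alpha^i_x$ continuously on $K_i$, with length at most $2w+E+O(\eps)$.

If $x\in K_i\cap B$, then $t=1$. Since $\kappa_\theta$ is $(w+E)$-good, $\alpha^i_x$ is $\sim_{2w+E+O(\eps)}$ to a concatenation of two corrected short paths. By Proposition \ref{prop:leaf}, this concatenation is $\sim_{2w+E+O(\eps)}$ to a short path from $x$ to $\varphi(x)$. So $\alpha^i_x$ is $(2w+E)$-good.

\emph{Step 2: the paths on two graphs in $B$.} Refine the triangulation so that $K_0$, $K_1$ and $B$ are subcomplexes, and so that $\varphi$ varies by less than $\eps$ on every simplex. Let $G_0$ be the $1$-skeleton of $B$. Let $G_1$ be the dual graph, which joins the barycenter of each tetrahedron of $B$ to the barycenters of its four faces.

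At the vertices of $G_i$ outside $K_i$, choose short paths from $x$ to $\varphi(x)$. Apply Lemma \ref{lem:interpolate} with $r=2w+E$ to the edges of $G_i$ not contained in $K_i$. This extends $\alpha^i$ to $K_i\cup G_i$.

\emph{Step 3: the paths on the rest of $B$.} As in the construction of a Heegaard splitting, $B$ is the union of regular neighbourhoods $N_0$ of $G_0$ and $N_1$ of $G_1$ with disjoint interiors. Put $M_i=K_i\cup N_i$.

There is a retraction $r_i:M_i\to K_i\cup G_i$ that keeps each point of $B$ in its tetrahedron. For $i=0$, use the linear projection onto $(K_0\cap B)\cup G_0$, which is a full subcomplex of the barycentric subdivision of $B$. For $i=1$, note that $N_1$ meets each tetrahedron in a ball and each of its faces in a disc. Keep the discs in $K_1$ fixed and collapse the others to their centers. Then retract each ball onto the contractible set formed by its part of $G_1$ and its fixed discs.

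Finally, let $\alpha^i_x$ be the correction of $\alpha^i_{r_i(x)}$ to the endpoints $x$ and $\varphi(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $Y=M_0\cap M_1$, a polyhedron of dimension $2$. For $x\in Y$, follow $\alpha^0_x$ and return along $\alpha^1_x$. This gives a continuous family of closed curves of length at most
\[
4w+2E+O(\eps)=69.48+O(\eps)<70.
\]

Suppose that this family can be homotoped into $\Lambda_0M$. Then the curves bound discs that depend continuously on $x\in Y$. These discs give homotopies from $\alpha^0_x$ to $\alpha^1_x$ with fixed endpoints, continuous in $x$.

Consider the fibration over $M$ whose fiber over $x$ is the space of all paths from $x$ to $\varphi(x)$. Its sections $\alpha^0$ over $M_0$ and $\alpha^1$ over $M_1$ are homotopic over $Y$. By the relative homotopy lifting property, $\alpha^0$ can be deformed to agree with $\alpha^1$ on $Y$. We obtain a section over all of $M$, that is, a homotopy from the identity to $\varphi$. This is impossible, since $\varphi$ has degree zero.
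\end{proof}

This also completes the proof of Theorem \ref{thm:A}.

\section{Manifolds of small volume without short closed geodesics}\label{sec:examples}

We start from a classical object, the family of flat tori over a modular curve. The length of a closed geodesic of the fiber has no critical point as a function of the shape of the torus, however small its area. Every short curve therefore slides towards a cusp, and we close up the cusps in such a way that it shrinks to a point there.

\subsection{The construction}
For $\tau=x+iy$ in the upper half-plane $\mathbb H$, consider the flat metric of unit area
\[
q_\tau=\frac{|d\theta_1+\tau\,d\theta_2|^2}{y}=\frac{\eta^2}{y}+y\,d\theta_2^2,\qquad\eta=d\theta_1+x\,d\theta_2,
\]
on $\mathbb T^2=\R^2/\Z^2$. The group $SL_2(\Z)$ acts on $\mathbb H\times\mathbb T^2$, linearly on the second factor, and preserves this family of metrics.

Its principal congruence subgroup $\Gamma$ of level $3$ acts freely on $\mathbb H$. The quotient $X=\Gamma\backslash\mathbb H$ is a sphere with four cusps, which $SL_2(\Z)$ permutes transitively. We obtain a flat torus bundle $\Gamma\backslash(\mathbb H\times\mathbb T^2)\to X$. Over each cusp we use the coordinate $t=\log y\ge2$ and the identification
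\[
(x,\theta_1,\theta_2)\sim(x+3,\theta_1-3\theta_2,\theta_2).
\]
There $\eta$ is a connection form for the $\theta_1$-circles.

Fix a metric $h$ on $X$ that equals $dx^2+dt^2$ for $t\ge2$ in each cusp. Let $\lambda\ge1$ be a large constant, chosen below independently of the small parameter $\eps>0$. Give the total space the metric $\lambda^2h+\eps q$. Over a cusp this is
\begin{equation}\label{eq:cusp}
\lambda^2(dx^2+dt^2)+a(t)^2\eta^2+b(t)^2d\theta_2^2,\qquad a^2=\eps e^{-t},\quad b^2=\eps e^t.
\end{equation}

Let $t_1=\log(4/\eps)$, so that $b(t_1)=2$, and let $t_2=t_1+1$. Discard the regions $t>t_2$. Modify $a$ and $b$ smoothly on $(t_1,t_2]$ so that $a>0$ for $t<t_2$,
\begin{equation}\label{eq:ab}
\frac{a'}{a}\le-\frac12,\qquad 0\le\frac{b'}{b}\le\frac12,
\end{equation}
and so that near $t_2$ the function $b$ is constant and $a=2\pi\lambda(t_2-t)$. Collapse the $\theta_1$-circles at $t=t_2$.

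Each end becomes a disc bundle over a torus $Z=\{t=t_2\}$, and the metric \eqref{eq:cusp} is smooth across $Z$. The torus $Z$ is totally geodesic, being the zero set of the Killing field $\partial_{\theta_1}$. It is flat and rectangular, with sides $3\lambda$ and $b(t_2)\ge2$.

We have constructed a closed Riemannian $4$-manifold $M_\eps$, whose diffeomorphism type does not depend on $\eps$. By \eqref{eq:ab} we have $a<b$ and $ab\le\eps$ in the cusps. Hence
\begin{equation}\label{eq:vol}
\vol(M_\eps)\le C\lambda^2\eps\log(1/\eps).
\end{equation}

\subsection{Absence of short closed geodesics}

\begin{proposition}\label{prop:nogeo}
There is $\lambda$ such that $l(M_\eps)>1$ for all small $\eps$.
\end{proposition}

\begin{proof}
Let $\gamma$ be a unit speed closed geodesic of length at most $1$. Its projection $c$ to $X$ has $h$-length at most $1/\lambda$. For large $\lambda$, the curve $c$ therefore lies in a convex disc of radius $1/\lambda$, which we lift to $\mathbb H$.

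Over this disc $\mathbb T^2$ acts by isometries, so the momenta $p_i=\langle\gamma',\partial_{\theta_i}\rangle$ are constant. Put $u=p_2-xp_1$. Away from the tori $Z$, the geodesic equation gives
\begin{equation}\label{eq:newton}
\lambda^2\nabla_{c'}c'=-\tfrac12\nabla V,\qquad V=\frac{p_1^2}{a^2}+\frac{u^2}{b^2},
\end{equation}
where $\nabla$ refers to $h$. Outside the modified regions, $a^2=\eps/y$ and $b^2=\eps y$.

\emph{Case 1: $c$ meets the compact set $X_0$ obtained by removing the regions $t>3$.} If $p_1=p_2=0$, then $c$ is a closed geodesic in a convex disc. So $c$ is constant, and so is $\gamma$, a contradiction.

Otherwise $\eps V=yp_1^2+(p_2-xp_1)^2/y$ has no critical point on $\mathbb H$. The direction of $\nabla V$ depends only on the point and on $[p_1:p_2]\in\R P^1$. Take normal coordinates centered at a point of $c\cap X_0$. Let $\xi$ be the linear function with gradient $\nabla V/|\nabla V|$ at the center, minus the squared distance to the center.

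By compactness of $X_0$ and $\R P^1$, we can fix $\lambda$, independently of $\eps$, $p_1$ and $p_2$, so that on the disc of radius $1/\lambda$ the function $\xi$ is concave and $\langle\nabla\xi,\nabla V\rangle>0$. By \eqref{eq:newton},
\[
(\xi\circ c)''=\nabla^2\xi(c',c')-\frac{1}{2\lambda^2}\langle\nabla\xi,\nabla V\rangle<0.
\]
This is impossible for a periodic function.

\emph{Case 2: $c$ lies in a cusp $t>3$.} The geodesic is not contained in $Z$, because closed geodesics of $Z$ have length at least $2$. So it meets $Z$ in at most finitely many points. Elsewhere
\[
\lambda^2\ddot x=\frac{p_1u}{b^2},\qquad
\lambda^2\ddot t=p_1^2\frac{a'}{a^3}+u^2\frac{b'}{b^3},\qquad
\dot\theta_2=\frac{u}{b^2},
\]
where dots denote derivatives along $\gamma$.

Suppose $p_1\ne0$. Then $\gamma$ misses $Z$, on which $\partial_{\theta_1}$ vanishes. Since $x$ is periodic, $u$ vanishes somewhere on $\gamma$. Since $\dot u=-p_1\dot x$, we get $|u|\le|p_1|/\lambda\le|p_1|$ along $\gamma$. By \eqref{eq:ab},
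\[
\lambda^2\ddot t\le\frac{p_1^2}{2}\Big(\frac1{b^2}-\frac1{a^2}\Big)<0,
\]
a contradiction.

Suppose $p_1=0$ and $p_2\ne0$. If $t<t_1$ along $\gamma$, then $\ddot t>0$, again a contradiction. Otherwise $t\ge t_1-1$ along $\gamma$, so $b\ge2e^{-1/2}>1$. The coordinate $\theta_2$ is strictly monotone, so $\gamma$ winds around the $\theta_2$-circle. Its length is therefore greater than $1$, a contradiction.

Finally, suppose $p_1=p_2=0$. Then $\ddot x=0$, so $x$ is constant. At a point where $t$ is minimal, which is not on $Z$, the velocity of $\gamma$ vanishes. This last contradiction proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
For $n=4$, combine Proposition \ref{prop:nogeo} with \eqref{eq:vol} and let $\eps\to0$. A closed geodesic of a Riemannian product projects to a closed geodesic or a point in each factor. So for $n>4$ we may take the product of $M_\eps$ with the unit sphere $S^{n-4}$.

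By Guth's theorem \cite{Guth}, $M_\eps$ maps to a polyhedron $P$ of dimension at most $3$ with fibers of diameter at most $C\vol(M_\eps)^{1/4}$. For $n\ge8$, take $M_\eps\times M_\eps\times S^{n-8}$, omitting the last factor when $n=8$. This manifold has $l>1$ and small volume. It maps with small fibers to $P\times P\times S^{n-8}$, which has dimension at most $n-2$.
\end{proof}

\end{document}
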